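\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def \RR {\mathbb R}
\def \CC {\mathbb C}
\def \EE {\mathbb E}
\def \eps {\varepsilon}
\def \S {\mathcal S}
\def \X {\mathcal X}
\def \tr {\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Additive bounds for the number of geometric symmetrizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any convex body in $\RR^n$ can be made $\eps$-close to a Euclidean ball by $Cn^3\log^3 n + C\log\frac1\eps$ Steiner symmetrizations, and also by that many Minkowski symmetrizations. This is the correct order whenever the second term dominates. In addition, for any $\eta>0$, it suffices to use $C(\eta)n^{1+\eta}+Cn^{1-c(\eta)}\log\frac1\eps$ symmetrizations of either kind. Thus the estimate $Cn\log\frac1\eps$, which Klartag proved for Minkowski symmetrization and conjectured for Steiner symmetrization, can be improved by a power of $n$ once $\log\frac1\eps$ exceeds a power of $n$. The main tool is a short sequence of symmetrizations that annihilates all spherical harmonics of low degree exactly.
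\end{abstract}

\section{Introduction}

Let $n\ge2$. Write $D$ for the Euclidean unit ball of $\RR^n$, and $\sigma$ for the uniform probability measure on $S^{n-1}$. For $u\in S^{n-1}$ let $\pi_u$ be the reflection in $u^\perp$. The Minkowski symmetral of a convex body $K\subset\RR^n$ is
$$ \tau_u(K)=\frac{K+\pi_u(K)}{2}. $$
The Steiner symmetral $S_u(K)$ is obtained by sliding each chord of $K$ parallel to $u$ until its midpoint lies in $u^\perp$. One always has $S_u(K)\subset\tau_u(K)$. The first operation preserves $M^*(K)=\int h_K\,d\sigma$, where $h_K$ is the support function. The second preserves the volume radius $(Vol(K)/Vol(D))^{1/n}$.

We say that a sequence of symmetrizations $\eps$-rounds $K$ if the resulting body $\tilde K$ satisfies
$$ (1-\eps)rD\subset\tilde K\subset(1+\eps)rD, $$
where $r$ is the preserved quantity. For $0<\eps<\frac12$, let $N_M(n,\eps)$ be the least number such that any convex body in $\RR^n$ can be $\eps$-rounded by that many Minkowski symmetrizations. Define $N_S(n,\eps)$ likewise for Steiner symmetrizations, and let $N(n,\eps)$ be the larger of the two.

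Hadwiger \cite{H} bounded $N_S$ by a quantity of the form $(C\sqrt n/\eps^2)^n$. The study of high dimensions began with Bourgain, Lindenstrauss and Milman \cite{BLM1,BLM2}. If only a bounded distance from the ball is required, the order of magnitude was found by Klartag and Milman \cite{KM}:

\begin{theorem} \label{km}
If $Vol(K)=Vol(D)$, then $3n$ Steiner symmetrizations transform $K$ into a body $\tilde K$ with $cD\subset\tilde K\subset CD$.
\end{theorem}

For small $\eps$, the best published estimates that we know of are due to Klartag \cite{K}:

\begin{theorem} \label{klartag}
$N_M(n,\eps)\le Cn\log\frac1\eps$ and $N_S(n,\eps)\le Cn^4\log^2\frac1\eps$.
\end{theorem}

Klartag conjectured that $N_S(n,\eps)\le Cn\log\frac1\eps$ as well. Lower bounds are studied in \cite{BG}, random directions in \cite{BF,CD}, and an approach through surface area in \cite{FS}.

It is observed in \cite{K} that neither factor of $n\log\frac1\eps$ can be reduced in a bound of the form $f(n)g(\eps)$. We show that the true behavior is not of this product form. After an initial cost which is polynomial in $n$, each further digit of accuracy requires only a bounded number of symmetrizations.

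\begin{theorem} \label{additive}
For all $n\ge2$ and $0<\eps<\frac12$,
$$ N(n,\eps)\le Cn^3\log^3n+C\log\frac1\eps . $$
\end{theorem}

An almost linear initial cost already reduces the coefficient of $\log\frac1\eps$ by a power of $n$.

\begin{theorem} \label{power}
For any $\eta>0$ there are $c(\eta),C(\eta)>0$ such that for all $n\ge2$ and $0<\eps<\frac12$,
$$ N(n,\eps)\le C(\eta)\,n^{1+\eta}+Cn^{1-c(\eta)}\log\frac1\eps . $$
\end{theorem}

Two simple lower bounds complement these theorems.

\begin{proposition} \label{lower}
(i) Both $N_M(n,\eps)$ and $N_S(n,\eps)$ are at least $\frac14\log_2\frac1{n\eps}-C$.

(ii) For either symmetrization, a single sequence of directions that $\eps$-rounds all convex bodies has length at least $\frac{n-1}2\log_2\frac1{8\eps}-1$.
\end{proposition}

Hence for $\log\frac1\eps\ge Cn^3\log^3n$, both $N_M$ and $N_S$ equal $\log\frac1\eps$ up to numerical constants. By (ii), our bounds can only be attained by directions that depend on the body. The exact order for larger $\eps$ is not determined here. In particular, we do not know whether $N(n,\eps)\le C(n+\log\frac1\eps)$.

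\medskip
Let us describe the method. In the random process of \cite{K}, the factor $n$ comes from the harmonics of low degree. Those of degree larger than $d$, where $d\le n$, decay by a factor $e^{-cd/n}$ per symmetrization. We remove the low degrees altogether. For a function $f$ put $\tau_uf=\frac12(f+f\circ\pi_u)$. Let $T(n,d)$ be the least $\ell$ for which some product $\tau_{u_\ell}\cdots\tau_{u_1}$ annihilates all spherical harmonics of degrees $1,\dots,d$. Equivalently, the $2^\ell$ images of any unit vector under the subproducts of $\pi_{u_1}\cdots\pi_{u_\ell}$ form a spherical $d$-design.

\begin{theorem} \label{exact}
(i) $T(n,d)\le Cn^2d\log^2(n+d)$.

(ii) For any $\eta>0$ there is $A(\eta)\ge1$ such that $T(n,d)\le(2d)^{A(\eta)}n^{1+\eta}$.
\end{theorem}

\begin{theorem} \label{reduction}
For any integer $1\le d\le n$,
$$ N(n,\eps)\le C\big[T(n,d)+nd+n\log n\big]\log n+C\,\frac nd\,\log\frac1\eps . $$
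\end{theorem}

Theorem \ref{additive} follows from (i) with $d=n$. For Theorem \ref{power} we may assume $\eta\le1$, and apply (ii) with $\eta/3$ and $d=\lceil n^{c(\eta)}\rceil$, where $c(\eta)=\eta/(3A(\eta/3))$.

The proof of Theorem \ref{exact} builds the average over $O(n)$ out of averages over subgroups. Bannai, Nakata, Okuda and Zhao \cite{BNOZ} construct exact designs in this manner, by inserting zeros of spherical functions between subgroup averages. A related halving scheme is used for perfect shuffles of cards \cite{AH,GJRS}. For our bounds it is essential that the subgroup average be used only twice, however large $d$ is. This is achieved for two subspaces in Section \ref{two}, and for many subspaces in Section \ref{many}. Theorem \ref{reduction} is proved in Sections \ref{infty}--\ref{steiner}. The letters $c,C$ stand for positive numerical constants, which may change from line to line.

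\section{Spherical Harmonics and Words}

We refer to \cite{G} for background. Let $\S_k\subset L_2(\sigma)$ be the space of spherical harmonics of degree $k$, and let $G_k$ be the Gegenbauer polynomial with $G_k(1)=1$. An orthogonal map acts on functions by $Uf=f\circ U^{-1}$. We write $P=\binom{n+d}{d}$ for the dimension of the space of polynomials of degree at most $d$. Note that
$$ P\ge\max\{n,d\},\qquad \log P\le\min\{n,d\}\log(n+d). $$

A \emph{word} of length $\ell$ is a product of $\ell$ operators $\tau_u$ and any number of orthogonal maps. Words are contractions of $L_2(\sigma)$ that preserve each $\S_k$. Since $\tau_uU=U\tau_{U^{-1}u}$, every word has the form $U\tau_{u_\ell}\cdots\tau_{u_1}$. Thus $T(n,d)$ is the least length of a word that annihilates $\S_1,\dots,\S_d$. Such a word is called \emph{$d$-exact}.

A word on a subspace $E$ is also a word on $\RR^n$. If it is $d$-exact on $E$, then on polynomials of degree at most $d$ it coincides with the average over $O(E)$. Clearly $T(1,d)=1$. Also $T(2,d)\le\log_2d+2$, since $t$ symmetrizations, each bisecting the previous mirrors, produce invariance under rotation by $2\pi/2^{t-1}$.

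An orthogonal symmetrization is a product $\tau_{e_n}\cdots\tau_{e_1}$ over an orthonormal basis. It annihilates all odd functions. If the basis is uniformly distributed, then by \cite[Proposition 3.2]{K} the image $g'$ of $g\in\S_k$, $k\ge1$, satisfies
\begin{equation} \label{decay}
\EE\|g'\|_2^2\le\Big(\frac{k}{n-2+k}\Big)^{k/2}\|g\|_2^2 .
\end{equation}
The factor decreases with $k$. For $n=2$ the same proposition gives the factor $\frac12$. In all cases $\EE\|g'\|_2^2\le\frac23\|g\|_2^2$.

\begin{lemma} \label{approx}
For $0<\gamma<1$ there is a word of length at most $Cn\log(P/\gamma)$ whose norm on $\S_1\oplus\dots\oplus\S_d$ is at most $\gamma$.
\end{lemma}

\emph{Proof:} On this space, the expected squared Hilbert--Schmidt norm of a product of $t$ independent orthogonal symmetrizations is at most $(2/3)^tP$. \hfill $\square$

\begin{lemma} \label{l2}
Let $n\ge3$, $1\le d\le n$, $0<\delta<1$ and $f\in L_2(\sigma)$. There is a product $W$ of at most $T(n,d)+n+C\frac nd\log\frac1\delta$ operators $\tau_u$ with $\|Wf-\int f\,d\sigma\|_2\le\delta\|f\|_2$.
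\end{lemma}

\emph{Proof:} Apply a $d$-exact product, and then $\lceil\frac Cd\log\frac1\delta\rceil$ random orthogonal symmetrizations. For $k>d$ the factor in (\ref{decay}) is at most $(3/4)^{d/2}$. \hfill $\square$

\medskip
We also need some facts about a single random reflection. Let $n\ge3$, let $u$ be uniform, and put $Rg=\EE_u\,g\circ\pi_u$. For fixed $\theta$, the angle $\alpha$ between $\theta$ and $\pi_u\theta$ has density proportional to $\cos^{n-2}(\alpha/2)$. Hence $\pi_u\theta$ has the density $|\theta-\cdot\,|^{2-n}$ with respect to $\sigma$. By the classical expansion of this kernel, $R$ acts on $\S_k$ as multiplication by $\frac{n-2}{n-2+2k}$. Lieb's sharp Hardy--Littlewood--Sobolev inequality on the sphere \cite{L} states that $\langle Rg,g\rangle\le\|g\|^2_{2(n-1)/n}$. By H\"older's inequality,
\begin{equation} \label{hls}
\langle Rg,g\rangle\le\mu^{1/(n-1)}\|g\|_2^2\qquad\text{if }\ \sigma(g\ne0)\le\mu .
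\end{equation}
This will twice lead us to the recursion
\begin{equation} \label{rec}
m_0\le e^{-1},\qquad 0\le m_{t+1}\le\Big(1-\tfrac18\big(1-m_t^{1/(n-1)}\big)\Big)m_t .
\end{equation}
Here $\log\frac1{m_t}$ increases at each step by at least $c\min\{1,\frac1n\log\frac1{m_t}\}$. Therefore
\begin{equation} \label{recsol}
m_t\le e^{-\ell}\qquad\text{for } t\ge C(n\log n+\ell).
\end{equation}
Finally, recall that $\sigma\{u;\,|\langle\theta,u\rangle|\le t\}\le t\sqrt n$, and that a cap of Euclidean radius $\gamma\le1$ has measure at least $(\gamma/3)^n$.

\section{Merging Two Subspaces} \label{two}

Throughout this section $n\ge3$ and $d\ge2$. Put $g_k(\theta)=G_k(\cos\theta)$. Then $|g_k|\le1$, and by Bernstein's inequality $|g_k'|\le d$ and $|g_k''|\le d^2$ for $k\le d$. We need a way to annihilate one degree while staying away from the zeros of the other degrees. Gegenbauer polynomials may have common zeros, so we use sums of two values.

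\begin{lemma} \label{separation}
For each even $k\in[2,d]$ there are real $\alpha_k,\beta_k$ such that, with $\kappa=P^{-C}$,
$$ g_k(\alpha_k)+g_k(\beta_k)=0,\qquad |g_k'(\alpha_k)|\ge\kappa, $$
and $|g_j(\alpha_k)+g_j(\beta_k)|\ge\kappa$ for all even $j\in[2,d]$ other than $k$.
\end{lemma}

\emph{Proof:} The function $g_j$ solves
\begin{equation} \label{ode}
g''+pg'+\lambda_jg=0,\qquad p=(n-2)\cot\theta,\quad\lambda_j=j(j+n-2).
\end{equation}
Let $\theta_0$ be the first positive zero of $g_k$. Then $\theta_0\ge1/d$. By interlacing, $\cos\theta_0$ is at least the positive zero $n^{-1/2}$ of $G_2$, and so $p_0=p(\theta_0)\ge\frac12$. By (\ref{ode}), $g_j^2+g_j'^2/\lambda_j$ is non-increasing on $(0,\pi/2]$. Hence for even $j\in[2,d]$,
$$ M_j:=|g_j(\theta_0)|+|g_j'(\theta_0)|\ge|G_j(0)|=\prod_{i<j,\ i\text{ odd}}\frac{i}{n-2+i}\ge\frac1P . $$

Let $w_j,y_j$ be the solutions of (\ref{ode}) whose value and derivative at $\theta_0$ are $(1,0)$ and $(0,1)$ respectively. Thus $g_j=g_j(\theta_0)w_j+g_j'(\theta_0)y_j$. On the complex disc $|\theta-\theta_0|\le1/(2d)$ the coefficients of (\ref{ode}) are bounded by $P^C$. So there is $r=P^{-C}$ such that $|w_j|,|y_j|\le2$ and $|y_k'-1|\le\frac14$ for $|\theta-\theta_0|\le4r$. In particular $y_k$ has an analytic inverse $\theta(t)$ on $|t|\le r$, with values in this disc. Set
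$$ F_j(t)=g_j(\theta(t))+g_j(\theta(-t)). $$
These functions are even, $|F_j|\le4M_j$, and $F_k\equiv0$.

Fix $j\ne k$, and write $\Delta=\lambda_j-\lambda_k$ and $s=\theta-\theta_0$. Differentiating (\ref{ode}) we find
$$ y_k=s-\frac{p_0}2s^2+O(s^3),\qquad y_j-y_k=\Delta\Big(-\frac{s^3}6+\frac{p_0s^4}{12}\Big)+O(s^5), $$
and consequently
$$ y_j(\theta(t))=t-\frac\Delta6t^3-\frac{\Delta p_0}6t^4+O(t^5). $$
The constant term of $F_j$ is $2g_j(\theta_0)$. The coefficient of $t^4$ differs from $-\frac13\Delta p_0g_j'(\theta_0)$ by at most $4r^{-4}|g_j(\theta_0)|$. So one of these two coefficients has modulus at least $cr^4M_j$.

Let $q_j(t^2)$ be the Taylor polynomial of $F_j$ of degree four. Consider the points $t^2=h,2h,\dots,dh$, where $h=c'r^{10}/d^3$ and $c'$ is small. By Lagrange interpolation, the quadratic $q_j$ has modulus at least $cr^4h^2M_j$ at all but at most two of them. There are fewer than $d/2$ indices $j$, so some point is good for all $j$. At this point the Taylor remainder is at most $CM_j(dh)^3r^{-6}$, which is less than half of the lower bound. Take $\alpha_k=\theta(t)$ and $\beta_k=\theta(-t)$, and note that $|g_k'(\alpha_k)|\ge\frac34M_k$. \hfill $\square$

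\begin{proposition} \label{merge2}
If $n=n_1+n_2\ge3$, then
$$ T(n,d)\le2T(n_1,d)+2T(n_2,d)+Cnd\log P . $$
\end{proposition}

\emph{Proof:} Assume $n_1\le n_2$. Let $\Pi$ be the average over $O(n_1)\times O(n_2)$. In degrees up to $d$ it is a word of length $T(n_1,d)+T(n_2,d)$. It vanishes on $\S_j$ for odd $j$, which also settles the case $d=1$. For even $j$ it is the projection onto a single unit vector $\phi_j\in\S_j$. This vector is a Jacobi polynomial with parameters $(\frac{n_2}2-1,\frac{n_1}2-1)$, evaluated at $|x'|^2-|x''|^2$, where $x=(x',x'')$.

Fix a unit vector $e\in\RR^{n_1}$. By \cite[Theorem 7.32.1]{Sz}, $|\phi_j|$ attains its maximum at $e$, so $|\phi_j(e)|\ge1$. Let $Q$ be the average over the stabilizer of $e$. On $\S_j$ it is the projection onto the unit vector $z_j=\sqrt{\dim\S_j}\,G_j(\langle\cdot,e\rangle)$, and
$$ |\langle\phi_j,z_j\rangle|=|\phi_j(e)|/\sqrt{\dim\S_j}\ge P^{-1/2}. $$

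Fix a plane containing $e$, and let $e(\alpha)$ be its unit vector at angle $\alpha$ from $e$. Let $B_k$ be the following word of length one: rotate the plane by an angle $a_k$, and then symmetrize in the direction $e\big(\frac{a_k+\beta_k+\pi}2\big)$. The corresponding reflection exchanges $e(a_k)$ and $e(\beta_k)$. Hence
$$ c_{kj}:=\langle B_kz_j,z_j\rangle=\tfrac12\big(g_j(a_k)+g_j(\beta_k)\big). $$
Here $j,k$ run over the even integers in $[2,d]$, and the parameters run over the box $|a_k-\alpha_k|\le\kappa/(2d^2)$. By Lemma \ref{separation}, there is $\mu=P^{-C}\le P^{-1/2}$ with the following properties. For $k\ne j$, the number $c_{kj}$ has constant sign and modulus at least $\mu$ on the box. The number $c_{jj}$ has modulus at least $\mu$, and opposite signs, on the two faces where $a_j$ is extremal.

Apply Lemma \ref{approx} in $e^\perp$ with $\gamma=\mu^2/(2d)$. By integrating over slices parallel to $e^\perp$, we get a word $\tilde Q$ of length at most $Cn\log P$ with $\|\tilde Q-Q\|\le\gamma$ in degrees up to $d$. Consider
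$$ W=\Pi\;\tilde QB_2\tilde QB_4\cdots\tilde QB_{2\lfloor d/2\rfloor}\tilde Q\;\Pi . $$
On $\S_j$ it equals $f_j\Pi$, where the scalar $f_j=\langle W\phi_j,\phi_j\rangle$ is continuous on the box.

Substitute $\tilde Q=Q+(\tilde Q-Q)$ and expand $f_j$. The main term is $\langle\phi_j,z_j\rangle^2\prod_kc_{kj}$. A term with $i$ copies of $\tilde Q-Q$ retains all but at most $2i$ of these scalar factors, and the rest of it has modulus at most $\gamma^i$. Therefore, on the two faces where $a_j$ is extremal, the relative error is at most $(1+\gamma/\mu^2)^d-1<1$. So $f_j$ has opposite signs on these faces. By the Poincar\'e--Miranda theorem, the functions $f_j$ have a common zero, and there $W$ is $d$-exact. \hfill $\square$

\medskip
\emph{Proof of Theorem \ref{exact}(i):} Split $n$ repeatedly into almost equal halves, until the dimensions are at most two. At depth $l\le\log_2n$ there are at most $4^l$ terms, each of dimension at most $2n/2^l$. Hence each depth contributes at most $Cn^2d\log(n+d)$. \hfill $\square$

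\section{Merging Many Subspaces} \label{many}

Each merging doubles the number of symmetrizations per coordinate. To approach a linear bound, we merge many subspaces at once. Fix integers $b\ge4$ and $d\ge1$.

\begin{proposition} \label{mergeb}
There is an integer $m_0\le(2d)^{Cb}$ such that $T(bm,d)\le2b\,T(m,d)$ for every multiple $m$ of $m_0$.
\end{proposition}

Let $n=bm$, and now let $\Pi$ be the average over $O(m)^b$. We shall find a single $U\in O(n)$ such that $\Pi U\Pi$ annihilates $\S_1,\dots,\S_d$.

Let $H=\{s\in\CC^b;\ \sum s_i=0\}$, with $\langle s,s'\rangle=\frac1b\sum s_i\overline{s_i'}$. On any space that is split into $b$ blocks of equal dimension, let $A_s$ be the operator that multiplies the $i$-th block by $s_i$. Let $\X_k$ be the space of polynomials in $(s,t)\in H\times H$, with real coefficients, that are homogeneous of degree $k$ in each of $s,t$. Put $\X=\X_1\oplus\dots\oplus\X_d$. Its dimension $M$ is at most $(d+1)^{2b}$. We equip $\X$ with the $L_2$ scalar product of the uniform probability measure on $\{|s|=|t|=1\}$. The summands are then orthogonal.

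\begin{lemma} \label{target}
Let $n\ge Cbd^6$. There is $y\in\X$ with $\|y\|\le4d^2$ and the following property. If $U\in O(n)$ satisfies
\begin{equation} \label{traces}
\sum_{k=1}^d\tr(A_sUA_tU^*)^k=y(s,t)\qquad\text{for all real } s,t\in H,
\end{equation}
then $\Pi U\Pi$ annihilates $\S_1,\dots,\S_d$.
\end{lemma}

\emph{Proof:} For a symmetric matrix $A$ write $q_A(x)=\langle Ax,x\rangle$. Let $[f,g]=(f(\partial)g)(0)$, an $O(n)$-invariant scalar product on polynomials. Then, as formal series,
\begin{equation} \label{det}
\sum_j\frac{[q_A^j,q_B^j]}{4^jj!^2}z^j=\det(I-zAB)^{-1/2}=\exp\sum_k\frac{\tr(AB)^k}{2k}z^k .
\end{equation}
Indeed, for $A\ge0$ the left side is the expectation of $e^{zq_B/2}$ under the Gaussian measure of covariance $A$, and all coefficients are polynomials in $A$.

Write $\det(I-zA)^{-1/2}=\sum h_j(A)z^j$. Averaging over $O(n)$ projects $q_B^j$ onto the line spanned by $q_I^j$. So for $A=A_s$ and $B=UA_tU^*$, the average of (\ref{det}) over $U$ is
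$$ Z(z)=\sum_j\frac{h_j(A_s)h_j(A_t)}{h_j(I)}z^j . $$
Define $y_k\in\X_k$ by $\log Z=\sum y_kz^k/(2k)$, and put $y=y_1+\dots+y_d$.

Assume (\ref{traces}). Then for $j\le d$, the number $[q_{A_s}^j,Uq_{A_t}^j]$ equals its average over $O(n)$. Expand $q_{A_s}^j=\sum_{i\le j}|x|^{2j-2i}f_i$ with $f_i$ harmonic of degree $2i$, and expand $q_{A_t}^j$ similarly with components $f_i'$. By invariance,
$$ [q_{A_s}^j,Uq_{A_t}^j]=\sum_{i=0}^jc_{ij}\langle f_i,Uf_i'\rangle,\qquad c_{ij}>0, $$
and the average is the term $i=0$. All the components are $O(m)^b$-invariant. If $\Pi U\Pi$ vanishes on $\S_{2i}$ for $1\le i<j$, we conclude that $\langle f_j,Uf_j'\rangle=0$. Modulo $|x|^2$, the powers $q_{A_s}^j$ span the invariant forms of degree $2j$. So the components $f_j$ span $\Pi\S_{2j}$, and $\Pi U\Pi$ vanishes on $\S_{2j}$. Induction gives the required property, as $\Pi$ annihilates the odd degrees.

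It remains to bound $y$. Let $s,t\in H$ be complex unit vectors. Then $\tr A_s=0$, and $|\tr A_s^k|\le nb^{(k-2)/2}$ for $k\ge2$. With $\xi_s=\frac1n\tr A_s^2$ we get, for $|v|=\sqrt j$ and $1\le j\le d$,
$$ \det\big(I-v\sqrt{2/n}\,A_s\big)^{-1/2}=e^{\xi_sv^2/2}\Big(1+O\big(j^{3/2}\sqrt{b/n}\big)\Big). $$
By Cauchy's estimate and Stirling's formula, $(2/n)^{j/2}h_j(A_s)$ differs from the $j$-th coefficient of $e^{\xi_sv^2/2}$ by at most $Cj^2\sqrt{b/n}/\sqrt{j!}$. That coefficient has modulus at most $1/\sqrt{j!}$. Also $h_j(I)=\frac{(n/2)^j}{j!}(1+O(j^2/n))$. Therefore, up to degree $d$, the coefficients of $Z$ and of
$$ Z_0(z)=(1-\xi_s\xi_tz^2)^{-1/2} $$
differ in total by at most $Cd^3\sqrt{b/n}\le\frac14$. The coefficients of $1/Z_0$ have absolute sum at most $2$. So up to degree $d$, those of $Z/Z_0-1$ have absolute sum at most $\frac12$, and those of $\log(Z/Z_0)$ are bounded by $1$. The coefficients of $\log Z_0$ are also bounded by $1$. Thus $|y_k(s,t)|\le4k$. \hfill $\square$

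\medskip
We solve (\ref{traces}) by a direct sum of unitary matrices. For $r$ divisible by $b$ and $V\in U(r)$, define $Y=Y(V)\in\X$ by
$$ Y=Y_1+\dots+Y_d,\qquad Y_k(s,t)=\tr(A_sVA_tV^*)^k . $$
The limit of the covariances below, for fixed $d$, is known \cite{MSS}. We need an error which is polynomial in $d$.

\begin{lemma} \label{moments}
Let $V$ be uniform in $U(r)$, and assume that $\kappa:=Cd^{20}\sqrt{b/r}\le1$. Then for any unit vector $f\in\X$,
$$ \|\EE Y\|\le\kappa,\qquad\EE\langle Y,f\rangle^2\ge\frac1M-\kappa,\qquad\EE\|Y\|^4\le C'd^8 . $$
\end{lemma}

\emph{Proof:} Consider $\EE\prod_{i=1}^pY_{k_i}(s^i,t^i)$, where $p\le4$ and $s^i,t^i\in H$ are unit vectors. Let $\ell=\sum k_i\le4d$, and let $\gamma$ be a permutation of $\ell$ points with cycles of lengths $k_1,\dots,k_p$. Attach $A_{s^i}$ and $A_{t^i}$ to each point of the $i$-th cycle. By the Weingarten formula \cite[Lemma 2.1]{CM}, the expectation equals
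\begin{equation} \label{wg}
\sum_{\alpha\rho\beta=\gamma}\tr_\alpha(s)\,\mathrm{Wg}(\rho)\,\tr_\beta(t).
\end{equation}
Here $\tr_\alpha(s)$ is the product, over the cycles of $\alpha$, of the trace of the product of the attached matrices $A_{s^i}$, and $\tr_\beta(t)$ is defined likewise. Let $|\rho|$ be the least number of transpositions whose product is $\rho$. By \cite[Theorem 3.2]{CM}, for $r\ge4\ell^2$,
$$ |\mathrm{Wg}(\rho)|\le2r^{-\ell}(4/r)^{|\rho|},\qquad\mathrm{Wg}(id)=r^{-\ell}\big(1+O(\ell^4/r^2)\big). $$

A term of (\ref{wg}) vanishes if $\alpha$ or $\beta$ has a fixed point. Otherwise, let $e(\alpha)\ge0$ be $\ell$ minus twice the number of cycles of $\alpha$. Then $|\tr_\alpha(s)|\le r^{\ell/2}(b/r)^{e(\alpha)/2}$. So the term has modulus at most $2(b/r)^{e/2}$, where $e=e(\alpha)+e(\beta)+|\rho|$.

We count the terms with a given $e$. Write $\alpha=\alpha_1\alpha_0$ and $\beta=\beta_0\beta_1$, where $\alpha_0,\beta_0$ consist of the cycles of length two, and put $\rho'=\alpha_0\rho\alpha_0$. Then
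$$ \gamma=\alpha_1\rho'(\alpha_0\beta_0)\beta_1,\qquad|\alpha_1|+|\rho'|+|\beta_1|\le2e . $$
There are at most $\ell^{12e}$ choices of $\alpha_1,\rho',\beta_1$. They determine $\alpha_0\beta_0$, which has at most $4+2e$ cycles. The involution $\alpha_0$ conjugates $\alpha_0\beta_0$ to its inverse, so it is determined by its value at one point of each cycle. Hence there are at most $\ell^{4+14e}$ terms, and those with $e\ge1$ contribute $O(d^{18}\sqrt{b/r})$ in total. In particular (\ref{wg}) is $O(d^4)$. Since $\overline{Y(s,t)}=Y(\bar s,\bar t)$, this proves the bound on the fourth moment.

If $e=0$, then $\gamma=\alpha\beta$, where $\alpha,\beta$ are perfect matchings. Their union consists of even cycles, each of which splits into two cycles of $\gamma$ of equal length, exchanged by both $\alpha$ and $\beta$. For $p=1$ there are no such terms, which bounds $\EE Y$. For $p=2$ they exist only when $k_1=k_2$, and then there are exactly $k_1$ of them. Thus
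$$ \Big|\,\EE\,Y(s,t)\overline{Y(s',t')}-\sum_{k=1}^dk\langle s,s'\rangle^k\langle t,t'\rangle^k\Big|\le\kappa . $$
The reproducing kernel of $\X_k$ is $\dim(\X_k)\langle s,s'\rangle^k\langle t,t'\rangle^k$, and the remaining bound follows. \hfill $\square$

\medskip
The next lemma is a variant of the existence theorems for designs in \cite{SZ,Ka}.

\begin{lemma} \label{sums}
Let $\Gamma\subset\RR^M$ be path-connected and contained in the centered ball of radius $\Lambda$. Assume that its convex hull contains the centered ball of radius $a$. Then $x\in\RR^M$ is a sum of $q$ points of $\Gamma$, whenever $q\ge CM^3(\Lambda+|x|)/a$.
\end{lemma}

\emph{Proof:} By Carath\'eodory's theorem there are $v_1,\dots,v_J\in\Gamma$, $J\le4M^2$, whose convex hull contains all the points $\pm ae_i$. Hence on the centered ball $B$ of radius $a/\sqrt M$ we may write $w=\sum\lambda_j(w)v_j$, with continuous convex weights. Let $\gamma:[1,J]\to\Gamma$ be a path with $\gamma(j)=v_j$. Put $L_j=q(\lambda_1+\dots+\lambda_j)$, and
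$$ \Phi(w)=\sum_{i=1}^q\gamma\Big(1+\sum_{j<J}\min\{1,(i-L_j)_+\}\Big). $$
The $i$-th summand is $v_j$ when $L_{j-1}+1\le i\le L_j$. The number of such $i$ lies between $q\lambda_j-2$ and $q\lambda_j$, so $|\Phi(w)-qw|\le4J\Lambda$. Thus $w\mapsto w+(x-\Phi(w))/q$ maps $B$ continuously into itself. At a fixed point, $\Phi(w)=x$. \hfill $\square$

\medskip
\emph{Proof of Proposition \ref{mergeb}:} We use Lemma \ref{moments} and the inequality $\EE|\xi|\ge(\EE\xi^2)^{3/2}(\EE\xi^4)^{-1/2}$. They show that for a suitable $r\le(2d)^{Cb}$ and all unit vectors $f\in\X$,
$$ \EE\langle Y,f\rangle_+\ge4a,\qquad a=cM^{-3/2}d^{-4}. $$

Let $V,V'$ be independent and uniform. Write $V'=Ve^{iX}$, where $X$ is a Hermitian function of $V^*V'$ of norm at most $\pi$. Then $V$ is independent of $X$. For fixed $X$, the curve $t\mapsto Y(Ve^{itX})$ is an exponential sum with frequencies in $[-2\pi d,2\pi d]$. By the invariance of the Haar measure, the coefficients of distinct frequencies are orthogonal as functions of $V$. Hence
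$$ \EE\max_{0\le t\le1}\|Y(Ve^{itX})\|\le(1+2\pi d)\big(\EE\|Y\|^2\big)^{1/2}\le Cd^3 . $$
Fix $V$ for which the expectation over $V'$ obeys this bound. Let $\Gamma$ be the union of those curves on which the maximum is at most $\Lambda$. They all start at $Y(V)$, so $\Gamma$ is path-connected. Moreover, $Y(V')\in\Gamma$ outside an event of probability at most $Cd^3/\Lambda$. By the Cauchy--Schwarz inequality, for a suitable $\Lambda\le(2d)^{Cb}$ this event contributes at most $2a$ to $\EE\langle Y(V'),f\rangle_+$. Hence $\sup_\Gamma\langle\cdot,f\rangle\ge2a$ for all unit $f$, and the convex hull of $\Gamma$ contains the centered ball of radius $a$.

By Lemma \ref{sums} there is $q_0\le(2d)^{Cb}$ such that for $q\ge q_0$, every vector of norm at most $2d^2$ has the form $Y(V_1)+\dots+Y(V_q)$. Put $m_0=2q_0r/b$. If $m$ is a multiple of $m_0$, then $n=bm=2rq$ with $q\ge q_0$. Identify $\RR^n$ with $(\CC^r)^q$, so that the $i$-th block of $\RR^n$ is the sum of the $i$-th blocks of the summands. Choose $V_1,\dots,V_q$ with $\sum Y(V_i)=y/2$. The real trace is twice the real part of the complex trace, so $U=V_1\oplus\dots\oplus V_q$ satisfies (\ref{traces}). In degrees up to $d$, the operator $\Pi U\Pi$ is a word of length $2b\,T(m,d)$. \hfill $\square$

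\medskip
\emph{Proof of Theorem \ref{exact}(ii):} We may assume that $\eta=1/\log_2b$ for an integer $b\ge4$. By part (i), $T(n,d)\le B_0=(2d)^{Cb}$ for $n<b^2m_0$. A larger $n$ can be written as $n_1+n_2$, where $n_1=km_0b^l$ with $b\le k<b^2$, and $0\le n_2<m_0b^l\le n/4$. By Proposition \ref{mergeb},
$$ T(n_1,d)\le(2b)^lB_0\le B_0n^{1+\eta}. $$
By Proposition \ref{merge2}, with the convention $T(0,d)=0$,
$$ T(n,d)\le2B_0n^{1+\eta}+2T(n_2,d)+Cnd^2\log(n+d). $$
Induction on $n$ gives $T(n,d)\le(2d)^{C'b}n^{1+\eta}$. \hfill $\square$

\section{From $L_1$ to $L_\infty$} \label{infty}

A direct comparison of the $L_1$ and $L_\infty$ norms of a Lipschitz function would multiply $\log\frac1\eps$ by $n$. We avoid this loss by symmetrizing further. In this section $n\ge3$ and $1\le d\le n$. Put
$$ T_0=T(n,d)+nd+n\log n,\qquad\zeta=(ne^d)^{-10},\qquad\delta_0=\zeta^{C_0}, $$
where $C_0$ is a large numerical constant. For $\delta\le\delta_0$, each quantity of the form $Cn^5\log\frac1\delta$ below is then smaller than $\delta^{-1/100}$. Define
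$$ \omega_u(\theta)=\min\Big\{\frac12,\frac{2\sqrt\delta}{|\langle\theta,u\rangle|}\Big\}. $$
Its mean, in either variable, is at most $(\sqrt n+2)\delta^{1/4}\le\delta^{1/5}$.

\begin{lemma} \label{upgrade}
Let $\delta\le\delta_0$. Let $\mathcal K$ be a family of convex bodies, closed under one of the two kinds of symmetrization, which we denote by $K\mapsto K_u$. Assume that to each $K\in\mathcal K$ there corresponds a $2$-Lipschitz function $f_K:S^{n-1}\to[-\delta,\delta]$, and that for all $K$ and $u$,
\begin{equation} \label{onestep}
f_{K_u}\le\tau_uf_K+\omega_u\,|f_K-f_K\circ\pi_u| .
\end{equation}
If $\int(f_K)_+\,d\sigma\le\delta^{7/6}$, then $CT_0+C\frac nd\log\frac1\delta$ symmetrizations transform $K$ into a body $\tilde K$ with $f_{\tilde K}\le\delta^{1.03}$.
\end{lemma}

\emph{Proof:} Let $\gamma=\delta^{25/24}$. We keep a threshold $\lambda$, which starts at zero and is raised by $\gamma$ before each symmetrization. For the current body and threshold, put
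$$ \varphi=(f_K-\lambda)_+/\gamma,\qquad\varphi_u=(f_{K_u}-\lambda)_+/\gamma . $$
Then $\varphi\le1/\delta$. Raising the threshold replaces $\varphi$ by $(\varphi-1)_+$. So the set where the new function is positive has measure at most $\int\varphi^p$, for any $p>0$. The right side of (\ref{onestep}) is a convex combination of two values of $f_K$, and hence
\begin{equation} \label{phi}
\varphi_u\le\tau_u\varphi+\omega_u|\varphi-\varphi\circ\pi_u| .
\end{equation}
At every step we choose a direction that does at least as well as the average over $u$.

\emph{Stage 1.} Suppose that $\sigma(\varphi>0)\le\mu\le e^{-1}$. Square (\ref{phi}) and use (\ref{hls}). Since $1-\mu^{1/(n-1)}\ge\frac1n$,
$$ \EE_u\int\varphi_u^2\le\Big(\frac12+\frac12\mu^{\frac1{n-1}}+4\delta^{1/5}\Big)\int\varphi^2\le\Big(1-\frac18\big(1-\mu^{\frac1{n-1}}\big)\Big)\int\varphi^2 . $$
Initially $\int\varphi^2\le\delta^{1/12}$. So the successive values of $\int\varphi^2$ obey (\ref{rec}). By (\ref{recsol}), after $Cn\log\frac1\zeta+C\log\frac1\delta$ steps we have $\int\varphi^2\le\delta\zeta^n$, and thus $\int\varphi^3\le\zeta^n$.

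\emph{Stage 2.} Suppose that $\sigma(\varphi>0)\le\zeta^{n-1}$. Let $w_u(\theta)=1$ if $|\langle\theta,u\rangle|<\zeta$ or $\varphi(\pi_u\theta)>0$, and let $w_u(\theta)=(3/4)^p$ otherwise. When $|\langle\theta,u\rangle|\ge\zeta$ we have $\omega_u(\theta)\le\frac14$, and so (\ref{phi}) gives
$$ \varphi_u^p\le w_u\varphi^p+(w_u\varphi^p)\circ\pi_u . $$
On the same event, the density of $\pi_u\theta$ is at most $\zeta^{2-n}$. Therefore
$$ \EE_u\int\varphi_u^p\le2\Big((3/4)^p+\zeta\sqrt n+\zeta\Big)\int\varphi^p . $$
The factor is at most $1$ for $p=3$, and at most $e^{-d}$ for $p=10d$. It follows by induction that after $t$ steps of this stage we can ensure
$$ \int\Big(\varphi^3+\delta^{10d}e^{dt}\varphi^{10d}\Big)d\sigma\le\zeta^{n-1}. $$
Indeed, this holds for $t=0$, and at each step it supplies the required bound on $\sigma(\varphi>0)$ once the threshold is raised.

For $t=\lceil C\frac nd\log\frac1\delta\rceil$ we obtain $\sigma(\varphi\ge1)<(\gamma/3)^n$. Thus each cap of radius $\gamma$ contains a point where $f_{\tilde K}<\lambda+\gamma$, and so $f_{\tilde K}\le\lambda+3\gamma$ everywhere. We used at most $Cn\log\frac1\delta$ steps, hence $\lambda+3\gamma\le\delta^{-1/100}\gamma\le\delta^{1.03}$. \hfill $\square$

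\section{Proof for Minkowski Symmetrization} \label{minkowski}

\begin{lemma} \label{mphase}
Let $n\ge3$ and $\delta\le\delta_0$. If $M^*(K)=1$ and $|h_K-1|\le\delta$ on the sphere, then $CT_0+C\frac nd\log\frac1\delta$ Minkowski symmetrizations yield a body $\tilde K$ with $|h_{\tilde K}-1|\le\delta^{1.03}$.
\end{lemma}

\emph{Proof:} Since $h_{\tau_u(K)}=\tau_uh_K$, Lemma \ref{l2} lets us arrange that $\|h_K-1\|_2\le\delta^2$. Now apply Lemma \ref{upgrade} with $f_K=|h_K-1|$. \hfill $\square$

\medskip
\emph{Proof of Theorem \ref{reduction} for $N_M$:} The case $n=2$ is contained in Theorem \ref{klartag}. Let $n\ge3$ and $M^*(K)=1$. By Theorem \ref{klartag}, accuracy $\delta_0$ is reached in $Cn\log\frac1{\delta_0}\le CT_0$ steps. Then apply Lemma \ref{mphase} repeatedly, as long as $\delta>\eps$.

Write $L=\log\frac1\eps$. The numbers $\log\frac1\delta$ grow geometrically, so the total cost is at most
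$$ CT_0\log(2+L)+C\frac ndL . $$
Finally, $T_0\log(2+L)\le C(T_0\log T_0+L)$, and $\log T_0\le C\log n$ by Theorem \ref{exact}(i). \hfill $\square$

\section{Application to Steiner Symmetrization} \label{steiner}

Close to the ball, Steiner symmetrization satisfies (\ref{onestep}). We first have to reach this regime in an almost linear number of steps, and Theorem \ref{klartag} does not suffice for that. We use the moment of inertia, a standard tool in qualitative convergence proofs (see e.g. \cite{V}). Let $\nu=Vol/Vol(D)$, and put
$$ I(A)=\int_A|x|^2d\nu,\qquad\mathcal E(A)=\int_A\int_A|x-y|^{2-n}d\nu(x)d\nu(y). $$
The second moment of a centered interval $J$ equals $\frac14\int_J\int_J|t-t'|\,dt\,dt'$. Hence
$$ I(S_uK)=\int_K\Big(|x|^2-\langle x,u\rangle^2+\frac14\int_\RR|s|\,1_K(x+su)\,ds\Big)d\nu(x). $$
Averaging over $u$ in polar coordinates, we get
\begin{equation} \label{inertia}
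\EE_uI(S_uK)=\Big(1-\frac1n\Big)I(K)+\frac1{2n}\mathcal E(K).
\end{equation}
In particular $\mathcal E(D)=2I(D)$. If $Vol(K)=Vol(D)$, then $\mathcal E(K)\le\mathcal E(D)$ by the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}. Therefore
\begin{equation} \label{gap}
\EE_uI(S_uK)-I(D)\le\Big(1-\frac1n\Big)\big(I(K)-I(D)\big).
\end{equation}

The decay is faster when the body misses only a small part of the sphere. Let $K\subset D$ contain the origin in its interior, and let $\|\cdot\|_K$ be its gauge. Put
$$ \Psi(K)=\int_{D\setminus K}(1-|x|^2)\,d\nu,\qquad g(\theta)=1-\|\theta\|_K^{-n}. $$
In polar coordinates, $\Psi(K)=\int\!\int_{1-g}^1(1-s^{2/n})\,ds\,d\sigma$. Since $\frac2n(1-s)\le1-s^{2/n}\le\frac2n\log\frac1s$,
\begin{equation} \label{psi}
\|g\|_2^2\le n\Psi(K)\le2\|g\|_2^2 .
\end{equation}

\begin{lemma} \label{smallset}
Let $n\ge3$, and let $K$ be as above, with $\sigma(g>0)\le\mu\le1$. Then
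$$ \EE_u\Psi(S_uK)\le\Big(1-\tfrac18\big(1-\mu^{1/(n-1)}\big)\Big)\Psi(K). $$
\end{lemma}

\emph{Proof:} Let $F=D\setminus K$. Symmetrization changes $\Psi$ and $I$ by the same amount. For $x\in D$ we have $\int_D|x-y|^{2-n}d\nu(y)=\frac n2-\frac{n-2}2|x|^2$. Substituting $1_K=1_D-1_F$ in (\ref{inertia}), we obtain
\begin{equation} \label{half}
\EE_u\Psi(S_uK)=\frac12\Psi(K)+\frac1{2n}\mathcal E(F).
\end{equation}
The potential $w(x)=\int_F|x-y|^{2-n}d\nu(y)$ satisfies $-\triangle w=n(n-2)1_F$, so $\int|\nabla w|^2d\nu=n(n-2)\mathcal E(F)$. For any square integrable field $X$ with $\operatorname{div}X=1_F$ we have $\mathcal E(F)=-\int\langle\nabla w,X\rangle d\nu$. Hence
$$ \mathcal E(F)\le n(n-2)\int|X|^2d\nu . $$
Expand $g=\sum g_k$ into spherical harmonics, and take
$$ X=\frac xn\big(1-\|x\|_K^{-n}\big)_+\ \text{ in } D,\qquad X=-\frac1n\nabla\sum_k\frac{g_k(x/|x|)\,|x|^{2-n-k}}{n-2+k}\ \text{ outside } D. $$
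Both expressions have normal component $g/n$ on the sphere, so $\operatorname{div}X=1_F$. Moreover,
$$ \int_{\RR^n\setminus D}|X|^2d\nu=\frac1n\sum_k\frac{\|g_k\|_2^2}{n-2+k},\qquad(n-2)\int_D|X|^2d\nu=\Psi(K)-\frac{\|g\|_2^2}n . $$
The first identity is Green's formula. The second follows by integrating over the sphere, with $v=1-g$, the identity
$$ \frac{n-2}{n^2}\int_v^1s^{2/n}\Big(1-\frac vs\Big)^2ds=\int_v^1(1-s^{2/n})\,ds-\frac{(1-v)^2}n, $$
which is checked by differentiation in $v$. Inserting all this in (\ref{half}),
$$ \Psi(K)-\EE_u\Psi(S_uK)\ge\frac1{2n}\sum_k\frac{k\,\|g_k\|_2^2}{n-2+k}\ge\frac1{4n}\big(\|g\|_2^2-\langle Rg,g\rangle\big). $$
The lemma follows from (\ref{hls}) and (\ref{psi}). \hfill $\square$

\medskip
As in \cite{K}, we obtain outer bounds from the inclusion $S_u(K)\subset\tau_u(K)$. The required control of $M^*$ comes from the monotonicity of mixed volumes, $V(K,rD,\dots,rD)\le Vol(K)$ for $rD\subset K$. It gives
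\begin{equation} \label{mixed}
Vol(K)=Vol(D),\quad D\subset(1+\delta)K\qquad\Longrightarrow\qquad M^*(K)\le(1+\delta)^{n-1}.
\end{equation}

\begin{proposition} \label{start}
$N_S(n,\eps)\le Cn\log\frac n\eps$ for all $n\ge2$.
\end{proposition}

\emph{Proof:} Let $Vol(K)=Vol(D)$, and let $\gamma=(\eps/n)^{C_1}$ with $C_1$ large. By Theorem \ref{km} we may assume that $cD\subset K\subset CD$. By (\ref{gap}), $Cn\log\frac1\gamma$ steps yield a body $K_0$ with
$$ \Psi(K_0\cap D)\le I(K_0)-I(D)\le\gamma^{10}. $$
Put $L_0=K_0\cap D$, and define
$$ L_{t+1}=S_{u_t}\big((1+\gamma)L_t\cap D\big),\qquad K_{t+1}=S_{u_t}(K_t),\qquad m_t=n\Psi(L_t)/\gamma^2 . $$
Then $cD\subset L_t\subset(1+\gamma)^tK_t$. By (\ref{psi}), the set where $\|\theta\|_{L_t}>1+\gamma$ has measure at most $m_t$. Apply Lemma \ref{smallset} to the body $(1+\gamma)L_t\cap D$, which contains $L_t$. It lets us choose the directions $u_t$ so that (\ref{rec}) holds. By (\ref{recsol}), $m_t<(\gamma/3)^n$ for some $t\le Cn\log\frac1\gamma$. For $n=2$ this is already true at $t=0$.

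The gauge of $L_t$ is $C$-Lipschitz, so it is at most $1+C\gamma$ on the whole sphere. If $C_1$ is large, we conclude that $D\subset(1+\frac{\eps}{8n})K_t$. By (\ref{mixed}), $M^*(K_t)\le1+\eps/4$. Theorem \ref{klartag} provides $Cn\log\frac1\eps$ Minkowski symmetrizations that $\frac\eps4$-round $K_t$. The Steiner symmetrizations in the same directions bring $K_t$ into $(1+\eps)D$, and they preserve the inner ball. \hfill $\square$

\begin{lemma} \label{linear}
Put $f_K=\|\cdot\|_K-1$ on the sphere. If $|f_K|\le\delta<1$, then (\ref{onestep}) holds with $K_u=S_u(K)$.
\end{lemma}

\emph{Proof:} Wherever it exists, the gradient of $\|x\|_K$ has length at most $1+\delta$, and its scalar product with $x/|x|$ is at least $1-\delta$. So its distance from $x/|x|$ is at most $\sqrt{4\delta+\delta^2}$. Hence $\|x\|_K-|x|$ is $3\sqrt\delta$-Lipschitz.

Fix $\theta\in S^{n-1}$. If a dilate of $K$ contains both $\theta+su$ and $\pi_u\theta+su$, then its symmetral contains $\theta$. Thus for every real $s$,
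$$ \|\theta\|_{S_uK}\le\max\big\{\|\theta+su\|_K,\ \|\pi_u\theta+su\|_K\big\}. $$
The choice $s=0$ gives (\ref{onestep}) when $\omega_u(\theta)=\frac12$. Otherwise $t=\langle\theta,u\rangle$ satisfies $|t|>4\sqrt\delta$. Put $\Delta=f_K(\theta)-f_K(\pi_u\theta)$ and $s=-\Delta/(2t)$, so that $|s|\le\sqrt\delta$. Then
$$ |\theta+su|\le1-\frac\Delta2+\frac{s^2}2,\qquad|\pi_u\theta+su|\le1+\frac\Delta2+\frac{s^2}2 . $$
So both gauges are at most $1+\tau_uf_K(\theta)+4\sqrt\delta|s|$, and $4\sqrt\delta|s|=\omega_u(\theta)|\Delta|$. \hfill $\square$

\begin{lemma} \label{sphase}
Let $n\ge3$ and $\delta\le\delta_0/3$. If $Vol(K)=Vol(D)$ and $|f_K|\le\delta$, then $CT_0+C\frac nd\log\frac1\delta$ Steiner symmetrizations yield a body $\tilde K$ with $|f_{\tilde K}|\le\delta^{1.02}$.
\end{lemma}

\emph{Proof:} The hypotheses are preserved by Steiner symmetrization. Since $\int(1+f_K)^{-n}d\sigma=1$, Taylor's formula gives $\int f_K\,d\sigma\le n\delta^2$. Let $W$ be the product given by Lemma \ref{l2} for $f_K$. By Theorem \ref{exact}(i), its length is $\ell\le\delta^{-1/100}$.

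Apply the Steiner symmetrizations in the same directions, and call the result $K'$. By Lemma \ref{linear}, each step satisfies $f_{S_uK}\le\tau_uf_K+2\delta\omega_u$. The operators $\tau_u$ are monotone and preserve integrals. Therefore
$$ \int(f_{K'})_+\,d\sigma\le\int(Wf_K)_+\,d\sigma+2\ell\delta^{6/5}\le(n+1)\delta^2+2\delta^{1.19}\le\delta^{7/6}. $$
Lemma \ref{upgrade} now produces a body $K''$ with $f_{K''}\le\delta^{1.03}$. By (\ref{mixed}), $M^*(K'')\le1+2n\delta^{1.03}$.

Finally, take the directions given by Lemma \ref{mphase} for $K''/M^*(K'')$, with $3\delta$ in place of $\delta$. The Steiner symmetrizations in these directions preserve the inner ball, and yield
$$ \tilde K\subset\big(1+(3\delta)^{1.03}\big)\big(1+2n\delta^{1.03}\big)D\subset(1+\delta^{1.02})D . $$
\hfill $\square$

\medskip
\emph{Proof of Theorem \ref{reduction} for $N_S$:} The case $n=2$ is contained in Proposition \ref{start}. For $n\ge3$, that proposition gives $|f_K|\le\delta_0/3$ after $CT_0$ steps. Apply Lemma \ref{sphase} repeatedly, as long as $\delta>\eps/2$. The steps are counted exactly as in Section \ref{minkowski}. \hfill $\square$

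\section{Lower Bounds}

\emph{Proof of Proposition \ref{lower}:} (i) We adapt the zonotope example of \cite{K} so that it covers both symmetrizations. We may assume that $n\eps$ is smaller than a numerical constant. Let $e$ be a unit vector, let $K=D+\sqrt\eps\,[-e,e]$, and put $a=M^*([-e,e])$. Then $c/\sqrt n\le a\le1/\sqrt n$. The volume radius of $K$ is
$$ r=(1+na\sqrt\eps)^{1/n}\ge1+a\sqrt\eps-\eps/2, $$
and $r\le M^*(K)\le2$.

After $\ell$ symmetrizations of either kind, the body is contained in $D+\sqrt\eps Z$, where $Z$ is a sum of $2^\ell$ segments and $M^*(Z)=a$. If $K$ has been $\eps$-rounded, then $h_Z\ge a-3\sqrt\eps\ge a/2$ on the sphere. Choose a great circle on which the mean of $h_Z$ is at most $a$. The projection of $Z$ onto its plane is a polygon with at most $2^{\ell+1}$ sides. It has perimeter at most $2\pi a$, and contains a disc of radius $a-3\sqrt\eps$. Comparison with the regular circumscribed polygon gives
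$$ a\ge(a-3\sqrt\eps)(1+c4^{-\ell}). $$
Hence $4^{-\ell}\le C\sqrt{n\eps}$.

(ii) Let $\eps<\frac18$, let $u_1,\dots,u_\ell$ be the directions, and fix $x\in S^{n-1}$. Let $K$ be the convex hull of $(1-4\eps)D$ and the $2^\ell$ points $\pi_{u_1}^{i_1}\cdots\pi_{u_\ell}^{i_\ell}x$, where $i_j\in\{0,1\}$. If a body contains $y$ and $\pi_uy$, then both of its symmetrals contain $y$. So the final body contains $x$. If $K$ has been $\eps$-rounded, then $M^*(K)\ge1-\eps$; in the Steiner case we use Urysohn's inequality here. Thus $h_K>1-4\eps$ on a set of measure at least $\frac34$. This set is a union of $2^\ell$ caps, each of measure at most $(8\eps)^{(n-1)/2}$, and the bound follows. \hfill $\square$

\end{document}
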